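\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lb}{\mathrm{lb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\title{Job Shop Scheduling and Interval Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We apply discrepancy theory to makespan minimization in job shops. Let $\lb$ be the larger of the maximum machine load and the maximum job length. We reduce preemptive scheduling of an acyclic job shop to a sequence of vector balancing problems. Together with the recent proof of the Koml\'os conjecture, this gives a schedule of length $O(\lb)$. The bound is optimal, removes the $\log\log \lb$ factor from a theorem of Feige and Scheideler, and yields a constant-factor approximation for preemptive flow shops.

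The reduction does not cover jobs that revisit machines. For such instances on $m$ machines, a separate queueing argument gives a preemptive schedule of length $O(\lb\log\log m)$, improving on $O(\lb\log m/\log\log m)$. As a consequence, the non-preemptive job shop problem with at most $\mu$ operations per job has an $O(\log(m\mu)\log\log m)$-approximation. The previous guarantee was $O(\log^2(m\mu)/(\log\log(m\mu))^2)$.
\end{abstract}

\section{Introduction}

This paper constructs short job shop schedules by vector balancing, building on the method with which Bansal, Rohwedder and Svensson~\cite{BRS22} round flow time relaxations.

A \emph{job shop} has $m$ machines and a set of jobs. A job is a sequence of at most $\mu$ operations that must be executed in order. Operation $o$ needs a prescribed machine for an integer time $p_o\ge1$, and a machine runs one operation at a time. In a \emph{preemptive} schedule, operations may be interrupted and continued later. The objective is the makespan, that is, the length of the schedule. An instance is \emph{acyclic} if no job visits a machine twice. Flow shops, where all jobs visit the machines in the same order, are a special case. If $C$ is the largest machine load and $D$ the largest job length, then every schedule has length at least $\lb=\max\{C,D\}$.

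Leighton, Maggs and Rao~\cite{LMR94} proved that acyclic instances with unit processing times have schedules of length $O(\lb)$. Feige and Scheideler~\cite{FS02} showed that this fails for general processing times without preemption: some acyclic instances need length $\Omega(\lb\log\lb/\log\log\lb)$. With preemption, no superconstant gap is known, but neither an $O(\lb)$ bound nor a constant-factor approximation has been found, even for flow shops (see~\cite{FS02,BKS06,MS11}). To our knowledge, the best preemptive bounds are $O(\lb\log\log\lb)$ for acyclic instances~\cite{FS02} and $O(\lb\log m/\log\log m)$ in general~\cite{BKS06}.

\paragraph{An illustrative example.}
Suppose that the load of a machine is divided equally among operations of sizes $1,2,\dots,2^{\tau-1}$. Suppose also that we spread the operations of each size so that only $O(1)$ of them overlap at any time. Each size may then fill a constant fraction of some long interval, although its fair share is only $1/\tau$. That interval receives $\Theta(\tau)$ times more work than it can hold, with or without preemption.

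We therefore need a stronger guarantee. For each size, the excess over its fair share in an interval should grow \emph{sublinearly} with the length of the interval. The excesses of the different sizes then form a geometric series.

\paragraph{Interval discrepancy.}
A similar accumulation of errors occurs in flow time scheduling. It is controlled in~\cite{BRS22} by reducing to half-integral solutions and encoding each remaining decision as a sign. The signs are chosen to have low prefix discrepancy, with one coordinate for each machine and size class in the case of total flow time.

Job shops add two obstacles. Precedence constraints prevent us from rounding operations separately. Moreover, different machines see the decisions in different orders, so there is no common notion of a prefix. On the other hand, we can afford a discrepancy that grows slowly with the length of the interval. This lets us use the Koml\'os conjecture, now a theorem.

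\begin{theorem}[Guo, Fang and Lu~\cite{GFL26a}; see also~\cite{KL26}]\label{thm:komlos}
There is an absolute constant $\kappa\ge1$ such that any $v_1,\dots,v_n\in\R^d$ with $\|v_j\|_2\le1$ admit signs $\eps_j\in\{-1,1\}$ with $\|\sum_j\eps_jv_j\|_\infty\le\kappa$.
\end{theorem}

\subsection{Results}

Our main result settles the preemptive problem for acyclic instances.

\begin{theorem}\label{thm:acyclic}
Every acyclic job shop, and in particular every flow shop, has a preemptive schedule of length $O(\kappa^{8/7}\,\lb)=O(\lb)$.
\end{theorem}

The proof first spreads the start time of each operation uniformly over a window of length about $\lb$. It then halves the windows repeatedly, using signs to select the halves. Consecutive operations of a job share a sign, and we reserve idle time wherever the sign may change. The groups that share a sign are long enough to keep the idle time linear, and short enough to give vectors of bounded Euclidean norm.

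\paragraph{General job shops.}
If a job can revisit a machine, these vectors are no longer short. Here we fall short of a constant, but a different argument improves the bound of~\cite{BKS06} almost exponentially.

\begin{theorem}\label{thm:general}
Every job shop with $m\ge4$ machines has a preemptive schedule of length $O(\lb\log\log m)$.
\end{theorem}

We leave open whether the remaining factor can be removed.

\begin{conjecture}
Every job shop has a preemptive schedule of length $O(\lb)$.
\end{conjecture}

\paragraph{From preemptive to non-preemptive schedules.}
Let $P$ be the ratio of the largest to the smallest processing time, so that $P\le\lb$.

\begin{theorem}\label{thm:nonpre}
Let $\lambda=\log_2(2\min\{P,m\mu\})$. Every job shop with $m\ge4$ machines has a non-preemptive schedule of length $O(\lb\cdot\lambda\log\log m)$. Every acyclic job shop has one of length $O(\lb\cdot\lambda)$.
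\end{theorem}

The previous factors were $O(\log^2(m\mu)/(\log\log(m\mu))^2)$ in general~\cite{GPSS01} and $O(\log\lb\log\log\lb)$ for acyclic instances~\cite{FS02}. One logarithm is essentially necessary, even for approximating the optimum. For every fixed $\delta>0$, Mastrolilli and Svensson~\cite{MS11} rule out an $O(\log^{1-\delta}\lb)$-approximation unless $\mathsf{NP}$ has randomized quasi-polynomial time algorithms.

\paragraph{Algorithmic aspects.}
Our constructions take polynomial time in the unit-cost real-RAM model, so all these bounds are approximation guarantees. For Theorem~\ref{thm:acyclic} we use the deterministic algorithm of~\cite{GFL26b}, which finds the signs of Theorem~\ref{thm:komlos} for some absolute constant $\kappa$. The construction for Theorem~\ref{thm:general} is randomized and draws uniform real numbers.

\subsection{Outline}

Section~\ref{sec:acyclic} gives the reduction to discrepancy and proves Theorem~\ref{thm:acyclic}. Section~\ref{sec:general}, which can be read independently, proves Theorem~\ref{thm:general}. Section~\ref{sec:nonpre} removes preemptions and proves Theorem~\ref{thm:nonpre}.

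\subsection{Related work}

\paragraph{Job shops and packet routing.}
Preemptive flow shop scheduling is $\mathsf{NP}$-hard~\cite{GS78}. The first polylogarithmic approximation for job shops is due to Shmoys, Stein and Wein~\cite{SSW94}, and Section~\ref{sec:nonpre} adapts their way of flattening a schedule. For unit operations, Rothvo{\ss}~\cite{Rot13} reproved the theorem of~\cite{LMR94} by assigning waiting times to blocks of many lengths and fixing them from coarse to fine. Our windows follow this plan, with blocks that depend on the processing times.

\paragraph{Discrepancy and rounding.}
Rounding a fractional solution one bit at a time goes back to Lov\'asz, Spencer and Vesztergombi~\cite{LSV86}. We take from~\cite{BRS22} its combination with discrepancy bounds on intervals and with a geometric sum over size classes.

\paragraph{Queueing networks and heaps.}
Networks of preemptive last-come-first-served queues have product-form stationary distributions~\cite{BCMP75,Kel79}. Section~\ref{sec:general} proves a version of this fact in which the queues are replaced by the heaps of Cartier and Foata~\cite{CF69} and Viennot~\cite{Vie86}. It also uses the branching process of Moser and Tardos~\cite{MT10}, and Beck's idea~\cite{Bec91} of a random phase that leaves only small components unfinished.

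\section{Acyclic job shops}\label{sec:acyclic}

Round every processing time up to a power of two. This at most doubles $C$ and $D$, and a schedule for the new instance gives one for the old instance. Let $L=2^H$ be the smallest power of two that is at least the new $C$ and $D$. Then $L\le4\,\lb$. Write $O_{ik}$ for the set of operations on machine $i$ with $p_o=2^k$. All time intervals are half-open.

\subsection{The relaxation}

\begin{definition}
An \emph{$\alpha$-relaxed schedule} of length $T$ gives each operation a \emph{slot} $[t_o,t_o+p_o)\subseteq[0,T)$ such that:
\begin{enumerate}
\item the slots of each job are disjoint and appear in the prescribed order;
\item on each machine, the operations whose slots lie in an interval $I$ have total processing time at most $\alpha|I|$, for every $I$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:edf}
An $\alpha$-relaxed schedule of length $T$ yields a preemptive schedule of length $\alpha T$.
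\end{lemma}
\begin{proof}
Give $o$ the release time $\alpha t_o$ and the deadline $\alpha(t_o+p_o)$. Each machine always runs an unfinished released operation of earliest deadline. Suppose that a deadline $d$ is missed. Let $[t,d)$ be the longest interval ending at $d$ throughout which that machine runs operations with deadline at most $d$. These operations and the late one are released at or after $t$, and their total processing time exceeds $d-t$. This contradicts the second condition for $I=[t/\alpha,d/\alpha)$. Hence all deadlines are met, and the first condition gives the precedence constraints.
\end{proof}

\subsection{Reducing to half-integral decisions}

For each level $h\in\{0,\dots,H-1\}$, define the weight
\[
w_h(o)=\begin{cases}(p_o/2^h)^{5/4}&\text{if }p_o\le2^h,\\0&\text{otherwise.}\end{cases}
\]
Partition each job into \emph{$h$-segments} by scanning its operations in order and closing the current segment as soon as its weight reaches $1$. Every segment has weight less than $2$. The number of boundaries between $h$-segments of a job is at most the total weight of that job.

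Set $s_o=0$ for the first operation of each job. If $o'$ directly follows $o$, set
\[
s_{o'}=s_o+p_o+\sum_{h:\ o,o'\text{ lie in different $h$-segments}}2^h .
\]
Since $\sum_h2^hw_h(o)\le p_o\sum_{g\ge0}2^{-g/4}<7p_o$, the idle time inserted in a job is at most $7L$. Thus $s_o+p_o\le8L$ for all $o$.

We will choose one sign for each $h$-segment. Let $\eps_h(o)$ be the sign of the $h$-segment containing $o$. The signs determine \emph{windows} $W_h(o)=[a_h(o),a_h(o)+2^h)$ through
\[
a_H(o)=s_o,\qquad a_h(o)=a_{h+1}(o)+2^h\cdot\frac{1+\eps_h(o)}2 .
\]
We view level $h+1$ as a fractional solution in which $o$ starts at a uniform point of $W_{h+1}(o)$. This solution puts mass $1/2$ on each half of the window, and $\eps_h(o)$ selects one half. The final start time is $t_o=a_0(o)$, which lies in every window of $o$.

\begin{lemma}\label{lem:order}
For every choice of signs, the slots $[t_o,t_o+p_o)$ lie in $[0,9L)$, and the slots of each job are disjoint and correctly ordered.
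\end{lemma}
\begin{proof}
The first claim follows from $s_o\le t_o<s_o+L$. Let $o'$ directly follow $o$. If they share an $h$-segment, level $h$ moves them equally. Otherwise it moves $o$ by at most $2^h$ more than $o'$. The definition of $s_{o'}$ now gives $t_{o'}\ge t_o+p_o$.
\end{proof}

\subsection{Rounding half-integral decisions}

The next lemma balances intervals in many unrelated orders at once.

\begin{lemma}\label{lem:interval}
Consider finitely many sequences, each made of distinct elements of a finite set $X$ and each with a positive weight. Suppose that, for every $x\in X$, the sequences containing $x$ have total weight at most $2$. Then $X$ has a signing in which any $r$ consecutive entries of a sequence of weight $w$ have a signed sum of absolute value at most $Br^{1/8}w^{-1/2}$, where $B=90\kappa$.
\end{lemma}
\begin{proof}
A \emph{block} of size $2^q$ consists of the entries at positions $z2^q+1,\dots,(z+1)2^q$ of a sequence, for integers $z,q\ge0$. Give each $x\in X$ a vector $v_x$ with one coordinate per block. For a block of size $2^q$ in a sequence of weight $w$, the coordinate is $\sqrt w\,2^{-q/8}$ if the block contains $x$, and zero otherwise. Then
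\[
\|v_x\|_2^2\le2\sum_{q\ge0}2^{-q/4}<13 .
\]
By Theorem~\ref{thm:komlos}, there are signs for which each such block has a signed sum of absolute value at most $\sqrt{13}\,\kappa\,2^{q/8}w^{-1/2}$. Any $r$ consecutive entries split into blocks, with at most two of each size $2^q\le r$. The lemma follows because $2\sqrt{13}/(1-2^{-1/8})<90$.
\end{proof}

We choose the signs for $h=H-1,\dots,0$ in turn. At level $h$, let $X$ be the set of $h$-segments. For each machine $i$ and each $k\le h$, sort $O_{ik}$ by $a_{h+1}$ and replace every operation by its segment. Give this sequence the weight $2^{-5(h-k)/4}$. Its entries are distinct because the instance is acyclic; this is our only use of acyclicity. The sequences containing a segment have total weight equal to the weight of that segment. Hence Lemma~\ref{lem:interval} applies, and we use its signs.

For the analysis, fix $i$ and $k$. For $k\le h\le H$, the fractional number of operations of $O_{ik}$ that start in an interval $I$ is
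\[
N_h(I)=\sum_{o\in O_{ik}}\frac{|W_h(o)\cap I|}{2^h}.
\]
Initially we have
\begin{equation}\label{eq:initial}
N_H(I)\le|O_{ik}|\cdot\frac{|I|}{L}\le\frac{|I|}{2^k}.
\end{equation}

\begin{lemma}\label{lem:excess}
Let $A=(14B)^{8/7}$. For $k\le h\le H$ and every interval $I$ of length $u2^k$ with $u\ge1$,
\[
N_h(I)\le N_H(I)+Au^{3/4}.
\]
\end{lemma}
\begin{proof}
We use downward induction on $h$. The case $h=H$ is trivial. We first bound the change from level $h+1$ to level $h$, assuming the claim at level $h+1$.

Put $g=h-k$ and $\varphi(a)=|[a,a+2^h)\cap I|/2^h$. Then
\begin{equation}\label{eq:change}
N_h(I)-N_{h+1}(I)=\frac12\sum_{o\in O_{ik}}\eps_h(o)\,\varphi(a_{h+1}(o)+2^h)-\frac12\sum_{o\in O_{ik}}\eps_h(o)\,\varphi(a_{h+1}(o)).
\end{equation}
The function $\varphi$ is unimodal with maximum $\min\{1,u2^{-g}\}$. So for each $\theta>0$, the operations with $\varphi(a_{h+1}(o))>\theta$ are consecutive in our sequence. The same is true of those with $\varphi(a_{h+1}(o)+2^h)>\theta$.

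For all these operations, $W_{h+1}(o)$ meets $I$. It therefore lies in the interval $I'$ obtained by extending $I$ by $2^{h+1}$ on both sides. By~\eqref{eq:initial} and the induction hypothesis, their number is at most
\[
N_{h+1}(I')\le(1+A)(u+4\cdot2^g)\le10A\max\{u,2^g\}.
\]
Substitute $\varphi=\int_0^{\max\varphi}\mathbf 1[\varphi>\theta]\,d\theta$ in~\eqref{eq:change}, and apply Lemma~\ref{lem:interval} for each $\theta$. This gives
\begin{align*}
|N_h(I)-N_{h+1}(I)|
&\le\min\{1,u2^{-g}\}\cdot B\,\bigl(10A\max\{u,2^g\}\bigr)^{1/8}\,2^{5g/8}\\
&=B(10A)^{1/8}u^{3/4}\cdot
\begin{cases}(2^g/u)^{5/8}&\text{if }2^g\le u,\\(u/2^g)^{1/4}&\text{if }2^g>u.\end{cases}
\end{align*}
The same estimate holds at all higher levels. Summed over $g$, the last factor is at most
\[
\frac1{1-2^{-5/8}}+\frac1{1-2^{-1/4}}<10 .
\]
Hence $N_h(I)-N_H(I)\le10B(10A)^{1/8}u^{3/4}\le14BA^{1/8}u^{3/4}=Au^{3/4}$.
\end{proof}

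\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
Fix a machine $i$ and an interval $I$. Extend $I$ by $|I|$ on both sides to obtain $I''$. If the slot of $o\in O_{ik}$ lies in $I$, then $2^k\le|I|$, and $t_o\in W_k(o)$ implies $W_k(o)\subseteq I''$. There are thus at most $N_k(I'')$ such operations in $O_{ik}$. By~\eqref{eq:initial} and Lemma~\ref{lem:excess}, the operations on $i$ with slots in $I$ have total processing time at most
\[
\sum_{k:\,2^k\le|I|}2^k\left(|O_{ik}|\,\frac{3|I|}{L}+A\Bigl(\frac{3|I|}{2^k}\Bigr)^{3/4}\right)
\le3|I|+\frac{3^{3/4}A}{1-2^{-1/4}}\,|I|\le(3+15A)|I| .
\]
Together with Lemma~\ref{lem:order}, this gives a $(3+15A)$-relaxed schedule of length $9L$. Lemma~\ref{lem:edf} completes the proof. The construction solves $H=O(\log\lb)$ vector balancing problems, each of polynomial size.
\end{proof}

\section{General job shops}\label{sec:general}

We first construct a random schedule of length $O(\lb)$ that is exponentially unlikely to miss a given set of jobs. After $O(\log\log m)$ such rounds, the unfinished jobs form small groups that interact weakly. We schedule each group separately and then merge the schedules. The rounds and the merging use the same lemma, which we state abstractly.

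\subsection{Chains with conflicts}

\begin{definition}
A \emph{system} is a finite set of \emph{steps} $v$ with lengths $p_v>0$, partitioned into ordered \emph{chains}, together with a symmetric and reflexive conflict relation $\sim$. A schedule executes the steps of each chain in order, with preemption, and never runs two conflicting steps at once. The system is \emph{$\ell$-bounded} if each chain has length at most $\ell$ and $\sum_{v'\sim v}p_{v'}\le\ell$ for every step $v$.
\end{definition}

A job shop is an $\lb$-bounded system in which operations conflict when they use the same machine.

\begin{lemma}\label{lem:round}
An $\ell$-bounded system has a random schedule of length $16\ell$ for a subset of its chains such that, for every set $S$ of chains,
\[
\Pr[\text{no chain of $S$ is completed}]\le e^{-|S|/4}.
\]
The schedule can be sampled in expected polynomial time.
\end{lemma}

The next two subsections prove this lemma.

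\subsection{Random heaps}

A \emph{heap} is a finite word whose letters are steps, taken up to swaps of adjacent non-conflicting letters. Its occurrences are partially ordered by the transitive closure of the relation ``earlier and conflicting''. A \emph{pyramid with top $v$} is a heap with a unique maximal occurrence, labeled $v$.

Given an occurrence in a heap $\eta$, we can write $\eta=\pi\eta'$, where the pyramid $\pi$ consists of this occurrence and everything below it. We call this \emph{splitting off} the occurrence. Since $\sim$ is reflexive, splitting off the last occurrence of $v$ leaves no $v$ in $\eta'$.

For positive weights $(\rho_v)$, let $\rho(\eta)$ be the product of the weights of the occurrences in $\eta$, and let $Z(\rho)=\sum_\eta\rho(\eta)$. Call $\rho$ \emph{admissible} if $\sum_{v'\sim v}\rho_{v'}\le1/4$ for every $v$.

\begin{lemma}\label{lem:heap}
If $\rho$ is admissible, then $Z(\rho)$ is finite, and a heap with distribution $\rho(\eta)/Z(\rho)$ can be sampled in expected polynomial time. If $\rho'\ge\rho$ is also admissible, then
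\[
Z(\rho')/Z(\rho)\le\exp\Bigl(2\sum_v(\rho'_v-\rho_v)\Bigr).
\]
\end{lemma}
\begin{proof}
Number the steps $v_1,\dots,v_N$. The procedure $\textsc{Grow}(v)$ considers all $v'\sim v$ in this order. For each, it calls $\textsc{Grow}(v')$ independently with probability $2\rho_{v'}$. It returns the concatenation of the resulting words, followed by $v$. Each call makes at most $1/2$ recursive calls in expectation, so the branching process is subcritical.

Every pyramid $\pi$ with top $v$ is the output of a \emph{canonical run}, defined as follows. Delete the top. For each $v'\sim v$ in order, split off the last remaining occurrence of $v'$, if there is one, and recurse on that pyramid. Nothing is left at the end, because every occurrence other than the top lies at or below a non-top occurrence that conflicts with $v$.

In each call, the factors $1-2\rho_{v'}$ for the omitted recursive calls multiply to at least $1/2$. If $\pi$ has $b$ occurrences, its canonical run therefore has probability
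\begin{equation}\label{eq:run}
q(\pi)\ge2^{-b}\cdot2^{b-1}\frac{\rho(\pi)}{\rho_v}=\frac{\rho(\pi)}{2\rho_v}.
\end{equation}
Different pyramids have different canonical runs. So the total weight $\Pi_v$ of the pyramids with top $v$ is at most $2\rho_v$.

Now split off the last occurrences of $v_1,\dots,v_N$ from an arbitrary heap, in this order. This is a bijection between heaps and tuples $(\pi_1,\dots,\pi_N)$ in which $\pi_a$ is either empty or a pyramid with top $v_a$ that uses only $v_a,\dots,v_N$. Hence $Z(\rho)\le\prod_v(1+\Pi_v)<\infty$, and the factors of a random heap are independent.

We sample $\pi_a$ by rejection. With probability $1/2$, output the empty heap. Otherwise run $\textsc{Grow}(v_a)$. If the run is the canonical run of an allowed pyramid $\pi$, output $\pi$ with probability $\rho(\pi)/q(\pi)$, which is at most $1$ by~\eqref{eq:run}. If nothing is output, start again. A trial outputs each allowed $\pi$ with probability $\rho(\pi)/2$, and it succeeds with probability at least $1/2$.

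Finally, splitting off a marked occurrence is a bijection from heaps with a marked occurrence of $v$ to pairs consisting of a pyramid with top $v$ and an arbitrary heap. Thus $\rho_v\,\partial Z/\partial\rho_v=\Pi_vZ$, and so $\partial\ln Z/\partial\rho_v\le2$ for all admissible weights. Integrating along the segment from $\rho$ to $\rho'$ proves the last claim.
\end{proof}

\subsection{A stationary schedule}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We simulate a finite set of \emph{tokens}, each belonging to a chain. A token rests for time $8\ell$, executes its chain, and repeats. Its \emph{clock} records its progress in the current step or rest. The tokens that are not resting are the occurrences of a heap, labeled by their current steps.

A token is \emph{active} if it is resting or is maximal in the heap. The clocks of active tokens advance at unit rate, and all other clocks stand still. An \emph{event} occurs when a token finishes a step or a rest. The token then leaves its place and resets its clock. It either begins to rest or is appended to the heap with its next step as label. Maximal occurrences do not conflict, so the steps that run at any time are compatible.

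The initial state is random. Each chain receives a Poisson number of resting tokens, with mean $1$. The heap is drawn as in Lemma~\ref{lem:heap}, with $\rho_v=p_v/(8\ell)$. Each clock is uniform in its range, and all these choices are independent. Regard the resting tokens of a chain as unordered. On states with $n$ tokens, the distribution then has constant density, proportional to $(8\ell)^{-n}$, with respect to Lebesgue measure on the clocks.

\emph{The distribution is stationary.} The number of tokens never changes. It therefore suffices to show that the evolution up to time $t$ is, almost everywhere, injective and locally volume preserving. There are finitely many events up to time $t$. Over a period without events, the evolution is a translation. Consider a period with a single event, in its interior. The token concerned is active before and after the event, so its clock changes by a constant. Every other clock changes by an amount that depends only on the time of the event, and hence only on that token's clock. Locally this map is a shear, with determinant $1$.

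Composing these maps proves local volume preservation as long as no two events coincide. A first coincidence has probability zero. Indeed, at a rational time shortly before it, two active tokens would have equal remaining times, and such states form a null set. An event exactly at time $t$ is excluded in the same way.

For injectivity, run the process backwards. Active clocks now decrease. When one reaches zero, its token returns to the end of its previous step or rest; in the case of a step it is appended to the heap. This undoes each event. For example, if a token moving from $v$ to $v'$ changed the heap from $\eta v$ to $\eta v'$, the backward rule restores $\eta v$. This proves stationarity.

\emph{The probability bound.} Run the process for time $16\ell$. For every chain that some token executes from start to finish, keep one such execution, and discard all other work. Each token takes part in at most three executions, so the simulation takes expected polynomial time.

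Let $Y_t$ and $R_t$ count the tokens of chains in $S$ that are in the heap and at rest, respectively, at time $t$. A token that rests for more than $8\ell$ in total has two distinct rests, with a full execution between them. Hence, if no chain of $S$ is completed, then $\int_0^{16\ell}(Y_t-R_t)\,dt\ge0$. By convexity, the time average of $2^{Y_t-R_t}$ is then at least $1$. Markov's inequality, stationarity and independence give
\[
\Pr[\text{no chain of $S$ is completed}]\le\E\,2^{Y_0}\cdot\E\,2^{-R_0}.
\]
Since $R_0$ is Poisson with mean $|S|$, the second factor equals $e^{-|S|/2}$. The first equals $Z(\rho')/Z(\rho)$, where $\rho'$ doubles the weights of the steps in $S$. As the system is $\ell$-bounded, $\rho'$ is admissible and $\sum_v(\rho'_v-\rho_v)\le|S|/8$. By Lemma~\ref{lem:heap}, the first factor is at most $e^{|S|/4}$.
\end{proof}

\subsection{Completing all jobs}

When conflicts are sparse, every chain can be completed at a constant loss.

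\begin{lemma}\label{lem:merge}
Consider a system of $n$ chains, each of length at most $T$, and an integer $K\ge\log_2(2n)$. If $\sum_{v'\sim v}p_{v'}\le T/K$ for every step $v$, then all chains can be scheduled in time $224T$.
\end{lemma}
\begin{proof}
Cut each chain into $K$ pieces of equal length. If a step is cut, its parts inherit its conflicts. In each round, apply Lemma~\ref{lem:round} with $\ell=T/K$ to the first unfinished piece of every chain. Given the past, an unfinished chain advances with probability at least $1-e^{-1/4}>1/5$.

Count a finished chain as advancing in every round. If $X$ is the number of advances of a fixed chain in $14K$ rounds, then
\[
\Pr[X<K]\le2^K\,\E\,2^{-X}\le2^K(9/10)^{14K}\le2^{-K}\le\frac1{2n}.
\]
With probability at least $1/2$, all chains finish within time $14K\cdot16T/K=224T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
While two jobs have length at most $\lb/2$, append one to the other. This only adds precedence constraints and leaves $\lb$ unchanged. The total work is at most $m\cdot\lb$, so at most $2m$ jobs remain.

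Let $K=\lceil\log_2(16m)\rceil$, and let $p_{ij}$ be the total processing time of job $j$ on machine $i$. Call $j$ \emph{heavy on $i$} if $p_{ij}\ge\lb/K^3$, and \emph{light on $i$} otherwise. Its operations on $i$ are called heavy or light accordingly. Form a graph by joining two jobs if they are heavy on a common machine. A job is heavy on at most $K^3$ machines, and a machine has at most $K^3$ heavy jobs. So the maximum degree is at most $K^6$.

\emph{Phase 1: leaving small components.} Run $\lceil4\ln(8K^6)\rceil$ independent rounds of Lemma~\ref{lem:round}, one after another. This takes time $O(\lb\log K)$. Let $F$ be the set of jobs completed in none of them. With $\delta=1/(8K^6)$, we have
\begin{equation}\label{eq:spread}
\Pr[S\subseteq F]\le\delta^{|S|}\qquad\text{for every set $S$ of jobs.}
\end{equation}
A vertex in a graph of maximum degree $\Delta$ lies in at most $(4\Delta)^K$ connected sets of size $K$. Hence $F$ induces a component with at least $K$ jobs with probability at most $2m(4K^6\delta)^K=2m2^{-K}\le1/8$.

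Next fix a machine $i$. For the jobs that are light on $i$, put $x_j=p_{ij}K^3/\lb$. Then $0\le x_j\le1$ and $\sum_jx_j\le K^3$. Using $2^x\le1+x$ on $[0,1]$, expanding the product, and applying~\eqref{eq:spread}, we get
\[
\E\,2^{\sum_{j\in F}x_j}\le\E\prod_j\bigl(1+x_j\mathbf 1[j\in F]\bigr)\le\prod_j(1+\delta x_j)\le e^{\delta K^3}\le2 .
\]
So $\sum_{j\in F}x_j\ge K$ holds for some machine with probability at most $2m2^{-K}\le1/8$. By resampling if necessary, we may assume that:
\begin{enumerate}
\item[(a)] every component of $F$ has fewer than $K$ jobs;
\item[(b)] on every machine, the light operations of $F$ have total length at most $\lb/K^2$.
\end{enumerate}

\emph{Phase 2: scheduling each component.} Consider one component in isolation. By (a), $\lceil4\ln(2K)\rceil$ rounds of Lemma~\ref{lem:round} complete all its jobs with probability at least $1/2$. We can thus find, for each component, a preemptive schedule of length $T=16\,\lb\,\lceil4\ln(2K)\rceil$.

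\emph{Phase 3: merging.} Cut each of these schedules into time intervals of length at most $\lb/K$ on which the set of running operations is constant. Treat the intervals as steps, so that each component becomes one chain. Two steps conflict if they are equal, or if both run a light operation on the same machine. By (a), a step uses fewer than $K$ machines. By (b), the steps conflicting with it have total length at most
\[
\lb/K+K\cdot\lb/K^2\le T/K .
\]
Lemma~\ref{lem:merge} therefore schedules all the chains in time $224T$.

In the resulting schedule, a machine runs at most one light operation at a time. It also runs at most one heavy operation, since the jobs of $F$ that are heavy on it belong to a single component. Double each interval on which the set of running operations is constant, and run the light operations in the first half and the heavy ones in the second. This gives a feasible schedule for $F$ of length $448T$. Placed after Phase~1, it gives total length $O(\lb\log K)=O(\lb\log\log m)$.
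\end{proof}

\section{Non-preemptive schedules}\label{sec:nonpre}

Say that operation $o$ has \emph{class $k$} if $p_o\in(2^{k-1},2^k]$.

\begin{lemma}\label{lem:flatten}
If $\tau$ classes are non-empty, then a preemptive schedule of length $T$ can be turned into a non-preemptive schedule of length at most $8\tau T$.
\end{lemma}
\begin{proof}
Fix a non-empty class $k$ and divide time into cells of length $c=2^{k-2}$. Call a cell \emph{eligible} for an operation $o$ of this class if its left endpoint lies in the half-open interval from the start of $o$ to its completion. At most $c$ units of $o$ are processed outside its eligible cells. Since $p_o>2c$, more than $c$ units are processed inside them.

A machine does at most $c$ units of work in a cell. Hence any $r$ operations of class $k$ on one machine have at least $r$ eligible cells together. By Hall's theorem, they can be assigned to distinct eligible cells. The assignment can be found greedily, as the cells eligible for an operation are consecutive. Do this for every machine and class.

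Sort the used cells of all classes by their left endpoints, breaking ties arbitrarily. Process them in this order, spending time $2^k$ on a cell of class $k$ and running its operations in parallel. These operations use different machines. Along each job, the left endpoints of the assigned cells strictly increase, so the precedence constraints hold. Class $k$ takes time at most $2^k\lceil T/c\rceil\le8T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonpre}]
There are at most $2+\log_2P$ non-empty classes. Theorems~\ref{thm:acyclic} and~\ref{thm:general} and Lemma~\ref{lem:flatten} thus give the bounds in terms of $P$.

To replace $P$ by $m\mu$, we use the preprocessing of~\cite{SSW94}. A polynomial-time algorithm of Sevast'janov, stated there, schedules any job shop without preemption in time $C+O(m\mu^3p_{\max})$, where $p_{\max}$ is the largest processing time. So the jobs whose operations all have size at most $\lb/(m\mu^3)$ can be scheduled separately in time $O(\lb)$.

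At most $m^2\mu^3$ jobs remain, with $N\le m^2\mu^4$ operations in total. Raise each of their processing times that is below $\lceil\lb/N\rceil$ to this value. This at most doubles $\lb$, preserves acyclicity, and makes $P\le N$. The first part of the proof now applies.
\end{proof}

\end{document}
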